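\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{A Critical Determinant Estimate for Fourier Extension Operators:\\
The Endpoint Multilinear Restriction Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the multilinear restriction inequality of Bennett, Carbery and Tao
at the endpoint exponent $2/(n-1)$, without loss, for two classes of
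transversal hypersurfaces. The first consists of smooth hypersurfaces with
definite second fundamental form, in every dimension. This settles the
endpoint conjecture for the sphere and the paraboloid. The second consists
of all real-analytic surfaces in $\R^3$. Both results come from one
compensated-integrability estimate for the momentum-flux tensor of the waves.
\end{abstract}

\section{Introduction}

\subsection{The multilinear restriction problem}

Let $n\ge2$, and let $S_1,\dots,S_n$ be compact subsets of smooth
hypersurfaces in $\R^n$. Their extension operators are
\[
 E_jf(x)=\int_{S_j}e^{ix\cdot\xi}f(\xi)\,d\sigma_j(\xi),
\]
where $\sigma_j$ is surface measure. The $S_j$ are \emph{transversal} if
$\det(\nu_1,\dots,\nu_n)\ne0$ whenever each $\nu_j$ is a unit normal at a
point of $S_j$. Bennett, Carbery and Tao \cite{BCT} conjectured that
transversality implies
\begin{equation}\label{eq:main}
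 \Big\|\prod_{j=1}^nE_jf_j\Big\|_{L^{2/(n-1)}(\R^n)}
 \le C\prod_{j=1}^n\|f_j\|_{L^2(S_j)}.
\end{equation}
The exponent cannot be lowered. For $n=2$ the inequality follows from
Plancherel's theorem, and for hyperplanes it is the Loomis--Whitney
inequality.

It was shown in \cite{BCT} that \eqref{eq:main} holds on balls of radius $R$
with constant $C_\eps R^\eps$. That theorem underlies the Bourgain--Guth
method \cite{BG} and the Bourgain--Demeter decoupling theorem \cite{BD}.
Guth \cite{Guth} proved the endpoint for the companion Kakeya problem, and
his result reduces the loss to a power of $\log R$; see \cite{Bennett,Zhang}.
Tao \cite{Tao} removed the loss for every exponent larger than $2/(n-1)$.
The Mizohata--Takeuchi conjecture offered a route to the endpoint, but Cairo
\cite{Cairo} disproved it. To our knowledge, \eqref{eq:main} has remained open
for every $n\ge3$, even for the paraboloid.

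The logarithm has a simple origin. A wave follows straight tubes of width
$R^{1/2}$ over distance $R$. Reaching the unit scale therefore takes about
$\log\log R$ applications of the Kakeya inequality, each of which costs a
constant.

\subsection{The common determinant mechanism}

We start from Wang's critical density estimate for the Vlasov--Poisson
system \cite{Wang}. Wang applies Serre's compensated integrability
\cite{Serre18,Serre19} to the local mass--momentum tensor. He keeps its
divergence as a source term, and uses a pointwise lower bound on the
determinant to obtain a critical Lebesgue norm of the density.

A wave $u=Ef$ has a similar tensor. If $\nu$ is the normal field and
$v=\nu(D)u$, then $A=\operatorname{Re}(v\otimes\bar v)$ is positive
semidefinite. For a sum of $n$ transversal waves, the determinant of a local
average of $A$ dominates the product of the $n$ averaged densities. Serre's
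exponent $1/(n-1)$ is then exactly the one in \eqref{eq:main}.

The divergence of $A$ is not an integrable source. It is a second
derivative, so it has relative size $s^{-2}$ after averaging at scale $s$.
We test the tensor against a single convex function at all scales. On a cube
where the $n$ densities are roughly comparable, passing to a finer scale
increases the cost by a summable fraction of the cost already incurred.
Where they are far from comparable, there are two possibilities. Either the
determinant exceeds the product of the densities by a power of the scale, or
the dominant waves travel almost inside a proper subspace. The first gives a
summable gain. The second leads to inequalities in lower dimensions, and it
is the only place where we use more than smoothness and transversality.

Several other ingredients are borrowed. The link between positive tensors
and multilinear Kakeya bounds is not new; we recall it from recent work of
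De Philippis, Gennaioli, Pigati and Rindler. Conservation laws were used to
prove bilinear estimates in \cite{PV}. Splitting along a subspace comes from
the theory of Brascamp--Lieb inequalities \cite{BCCT}, and random grids come
from \cite{NTV}.

\subsection{Main results}

\begin{theorem}[Positively curved hypersurfaces]\label{thm:elliptic}
Let $n\ge2$. Let $S_1,\dots,S_n$ be transversal compact subsets of smooth
hypersurfaces in $\R^n$ whose second fundamental forms are definite. Then
\eqref{eq:main} holds.
\end{theorem}

\begin{theorem}[Analytic surfaces in $\R^3$]\label{thm:analytic}
Let $S_1,S_2,S_3$ be transversal compact subsets of real-analytic surfaces
in $\R^3$. Then
\[
 \int_{\R^3}|E_1f_1\,E_2f_2\,E_3f_3|\,dx\le C\prod_{j=1}^3\|f_j\|_{L^2(S_j)}.
\]
\end{theorem}

The second theorem assumes no curvature, and it covers the cone and the
hyperbolic paraboloid. A vector-valued form of the first, for neighbourhoods
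of the hypersurfaces, is Theorem~\ref{thm:thick}.

\begin{remark}[Scope of the results]
We do not prove \eqref{eq:main} for all smooth hypersurfaces. In that
generality, Theorem~\ref{thm:criterion} reduces the conjecture to the
degenerate configurations of Definition~\ref{def:F}. We can treat these only
under the hypotheses above.
\end{remark}

\paragraph{Notation and conventions.}
We put $p=1/(n-1)$ and read $L^{1/0}$ as $L^\infty$. Cubes have sides
parallel to the axes, and $x_Q$ is the centre of $Q$. We write $P_V$ for the
orthogonal projection onto $V$, and $A:B=\tr(AB)$ for symmetric matrices. The
\emph{spectrum} of a function is the support of its Fourier transform.
Constants $C_n$ depend only on $n$. Constants implicit in $\lesssim$ and
$\sim$ may also depend on the family of hypersurfaces, but never on the
functions or on the variable scales. Parametrized families are assumed
measurable.

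Section~\ref{sec:prelim} introduces the waves and their local averages.
Section~\ref{sec:det} proves the determinant estimate.
Section~\ref{sec:criterion} derives a criterion for \eqref{eq:main}, and
Section~\ref{sec:factor} verifies it for the two classes.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weights}

Let $w(x)=c_n(1+|x|^2)^{-n-1}$ have integral one, and put
$w_s=s^{-n}w(\cdot/s)$. Then $w_s(x)\sim w_s(y)$ when $|x-y|\lesssim s$. For
$0<s\le W$ we also have
\begin{equation}\label{eq:w}
 |\nabla^2w_s|\lesssim s^{-2}w_s,\qquad w_s*w_W\lesssim w_W,\qquad
 w_s\le(W/s)^nw_W.
\end{equation}

\begin{lemma}[Weighted multipliers]\label{lem:mult}
If $|\partial^\alpha b|\le Bs^{|\alpha|}$ for $|\alpha|\le n+1$, then
\[
 w_s*|b(D)u|^2\le C_nB^2\,w_s*|u|^2 .
\]
\end{lemma}

\begin{proof}
By translation and scaling, it suffices to take $s=1$ and evaluate at the
origin. The Fourier transform identifies $L^2(w)$ with $H^{-n-1}$.
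Multiplication by $b$ has norm at most $C_nB$ on $H^{n+1}$, hence also on
its dual.
\end{proof}

\subsection{Caps and densities}

Fix a small number $\delta>0$ depending only on $n$. When the index $j$ is
understood, $\xi'$ denotes $\xi$ with its $j$th coordinate removed. A
\emph{$j$-cap} is a set
\[
 \Sigma=\{\xi:\ \xi_j=\phi(\xi'),\ \xi'\in\Omega\},
\]
where $\Omega$ is a closed ball of radius at most one,
$\phi\in C^\infty(\R^{n-1})$, and $|\nabla\phi|\le\delta$ everywhere. Its
normal field $\nu=\nabla_\xi(\xi_j-\phi(\xi'))$ is defined on all of $\R^n$
and satisfies $|\nu-e_j|\le\delta$. We write
\[
 E_\Sigma f(x)=\int_\Omega e^{i(x'\cdot\xi'+x_j\phi(\xi'))}f(\xi')\,d\xi'.
\]

A \emph{system} consists of a collection of $j$-caps for each $j$, such that
each derivative of $\phi$ of order at least two is bounded uniformly over
the collections. We fix a system. A \emph{$j$-density} is a function
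\[
 \rho_j=\int|u_a|^2\,da,\qquad u_a=E_{\Sigma_a}f_a,\qquad
 M_j:=\int\|f_a\|_2^2\,da<\infty .
\]
Here $a$ ranges over a $\sigma$-finite measure space and the $\Sigma_a$ are
$j$-caps of the system. The representation is part of the data. We need
these superpositions because they arise when variables are integrated out.

Given densities $\rho_1,\dots,\rho_n$, none identically zero, put
\[
 \rho_{j,s}=w_s*\rho_j,\qquad \Pi=\prod_j\rho_j^{\,p},\qquad
 \Pi_s=\prod_j\rho_{j,s}^{\,p}.
\]
Each $u_a$ has spectrum in a ball of bounded radius, so
$|u_a|^2\lesssim w*|u_a|^2$. Its $L^2$ norm on every hyperplane
$\{x_j=\text{const}\}$ is a fixed multiple of $\|f_a\|_2$. Consequently, for
$s\ge1$,
\begin{equation}\label{eq:basic}
 \rho_j\lesssim s^n\rho_{j,s},\qquad \rho_{j,s}\lesssim s^{1-n}M_j .
\end{equation}
If $Q$ has side $W\ge s$, then \eqref{eq:w} gives
\begin{equation}\label{eq:average}
 \int_{2Q}\rho_{j,s}\lesssim|Q|\,\rho_{j,W}(x_Q).
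\end{equation}

Let $\CC(s)$ be the least constant such that
\begin{equation}\label{eq:defC}
 \int_Q\Pi\le\CC(s)\,|Q|\,\Pi_s(x_Q)
\end{equation}
for all densities and all cubes of side $s\ge1$. It is finite by
\eqref{eq:basic}. Our task is to bound it along a sequence $s\to\infty$.

\begin{definition}\label{def:F}
Let $J\subset\{1,\dots,n\}$ with $1\le|J|\le n-1$, and let $V$ be a subspace
of dimension $|J|$. For a cap $\Sigma$ put
\[
 \Sigma(V,r)=\{\xi\in\Sigma:\ \dist(\nu(\xi),V)\le2/r\}.
\]
The densities are \emph{$(J,V,r)$-confined} if, for $j\in J$, every $u_a$ in
$\rho_j$ has spectrum in $\Sigma_a(V,r)$. The system has the
\emph{factorization property} if there are $C$ and $r_0$ such that
\begin{equation}\label{eq:F}
 \int_Q\Pi\le C|Q|\,\Pi_r(x_Q)
\end{equation}
for all $J$, $V$ and $r\ge r_0$, all $(J,V,r)$-confined densities, and all
cubes $Q$ of side $r$.
\end{definition}

\section{The critical determinant estimate}\label{sec:det}

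\subsection{Compensated integrability in dual form}

Let $P$ be a continuous, compactly supported field of positive semidefinite
matrices on $\R^n$. Define
\[
 N(P)=\sup\Big\{\int P:\nabla^2\theta\ :\ \theta\text{ smooth and convex},\
 |\nabla\theta|\le1\Big\}.
\]
If $P\in C^1$, then $N(P)\le\|\Div P\|_{L^1}$, where $\Div$ is the row-wise
divergence. The next lemma is what Serre's transport argument
\cite{Serre18} gives before this last integration by parts.

\begin{lemma}[Serre's inequality]\label{lem:serre}
We have $\int(\det P)^p\le C_nN(P)^{np}$.
\end{lemma}

\begin{proof}
Assume $X=\int(\det P)^p>0$, and put $g=|B_1|X^{-1}(\det P)^p$. By Brenier's
theorem \cite{Brenier}, there is a convex, $1$-Lipschitz function $\theta$ on
$\R^n$ whose gradient pushes $g\,dx$ to Lebesgue measure on $B_1$. Its
Alexandrov Hessian $H$ satisfies $\det H=g$ almost everywhere on $\{g>0\}$
\cite{McCann}. The singular part of the distributional Hessian is positive
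semidefinite. Mollifying $\theta$ and using the arithmetic--geometric mean
inequality, we get
\[
 N(P)\ge\int P:H\ge n\int(g\det P)^{1/n}=n|B_1|^{1/n}X^{1-1/n}.\qedhere
\]
\end{proof}

\subsection{The wave tensors}

For a $j$-density, let $\nu_a$ be the normal field of $\Sigma_a$, and set
\[
 v_a=\nu_a(D)u_a,\qquad A_j=\int\operatorname{Re}(v_a\otimes\bar v_a)\,da,
 \qquad A_{j,s}=w_s*A_j .
\]
These tensors are positive semidefinite. We write
\[
 \mathbf A_s=\sum_jA_{j,s},\qquad \varrho_s=\sum_j\rho_{j,s}.
\]
As quadratic forms, $\mathbf A_s(x)\sim\mathbf A_s(y)$ when
$|x-y|\lesssim s$.

\begin{lemma}[Determinant and divergence]\label{lem:tensor}
There is $L_0\ge1$ such that the following hold at every point for
$s\ge L_0$.
\begin{enumerate}
\item[(i)] $\tr A_{j,s}\sim\rho_{j,s}$.
\item[(ii)] Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of $\mathbf A_s$,
and let $\rho_{(1)}\ge\dots\ge\rho_{(n)}$ be the numbers $\rho_{j,s}$ in
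decreasing order. Then $\mu_i\gtrsim\rho_{(i)}$. In particular,
$(\det\mathbf A_s)^p\gtrsim\Pi_s$.
\item[(iii)] $|\Div A_{j,s}|\lesssim s^{-2}\rho_{j,s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $s$, Lemma~\ref{lem:mult} applies to $\nu_a-e_j$ with $B=\delta$.
Hence $w_s*|v_a-e_ju_a|^2\le C_n\delta^2w_s*|u_a|^2$, and therefore
\[
 |A_{j,s}-\rho_{j,s}\,e_j\otimes e_j|\le C_n\delta\rho_{j,s}.
\]
This gives (i). Taking the top eigenvector, we also get
$A_{j,s}\ge\frac12\rho_{j,s}\,\omega_j\otimes\omega_j$ for a unit vector
$\omega_j$ with $|\omega_j-e_j|\le C_n\delta$. A sum of $i$ of the matrices
$\omega_j\otimes\omega_j$ has $i$ eigenvalues at least $\frac12$. The
min--max principle now gives (ii).

For (iii), fix $a$ and omit it from the notation. The divergence of
$v\otimes\bar v$ is the bilinear multiplier in $(u,\bar u)$ with symbol
$i\nu(\xi)\,\nu(\zeta)\cdot(\xi-\zeta)$. For $\xi,\zeta\in\Sigma$, Taylor's
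formula gives
\[
 \nu(\zeta)\cdot(\xi-\zeta)
 =\phi(\xi')-\phi(\zeta')-\nabla\phi(\zeta')\cdot(\xi'-\zeta')
 =\sum_{k,l\ne j}q_{kl}(\xi,\zeta)(\xi-\zeta)_k(\xi-\zeta)_l
\]
with uniformly smooth $q_{kl}$. Thus
$\Div(v\otimes\bar v)=\sum\partial_k\partial_lG_{kl}$. Each $G_{kl}$ is a
bilinear multiplier in $(u,\bar u)$ whose symbol can be taken uniformly
smooth and supported in a ball of bounded radius. Its kernel is
$O(w(y)w(z))$, so
\[
 |G_{kl}|\lesssim(w*|u|)^2\le w*|u|^2 .
\]
Take real parts, convolve with $w_s$, use \eqref{eq:w}, and integrate in $a$.
\end{proof}

The first consequence plays the role of the multilinear Kakeya inequality.

\begin{lemma}[A bounded number of steps]\label{lem:step}
Let $L_0\le s\le S\le s^B$, where $s$ and $S$ are powers of two. If $U$ is a
union of non-overlapping cubes of side $S$, then
$\int_U\Pi_s\lesssim_B\int_U\Pi_S$.
\end{lemma}

\begin{proof}
By iteration we may assume that $S\le s^2$ and that $U$ is a single cube. By
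homogeneity, assume $\rho_{j,S}(x_U)=1$ for all $j$. Let $\chi\ge0$ be a
cutoff at scale $S$, equal to one on $U$ and supported in $2U$.
Lemma~\ref{lem:tensor} and \eqref{eq:average} give
\begin{equation}\label{eq:top}
 N(\chi\mathbf A_s)\le\|\Div(\chi\mathbf A_s)\|_1
 \lesssim(S^{-1}+s^{-2})\int_{2U}\varrho_s\lesssim S^{n-1}.
\end{equation}
By Lemmas~\ref{lem:serre} and~\ref{lem:tensor}(ii),
$\int_U\Pi_s\lesssim S^n\sim\int_U\Pi_S$.
\end{proof}

\subsection{Refinement in a balanced cube}

Put $\eps=1/(16(n+4))$. Choose powers of two $s_0<s_1<\cdots$ with
\begin{equation}\label{eq:scales}
 s_k^{6/5}\le s_{k+1}\le s_k^{4/3}.
\end{equation}
The first scale $s_0\ge L_0$ is a large constant, on which finitely many
lower bounds are imposed below.

A cube $Q$ of side $W$ is \emph{balanced} if
\[
 \max_j\rho_{j,W}(x_Q)\le W^\eps\min_j\rho_{j,W}(x_Q).
\]
Let $h=W^{1-\eps}$, and let $Q^\circ$ be the set of points of $Q$ at
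distance at least $2h$ from $\partial Q$. Choose $\chi_Q\in C_c^\infty(Q)$
with $0\le\chi_Q\le1$, equal to one on $Q^\circ$ and zero within distance $h$
of $\partial Q$, such that $|\nabla^i\chi_Q|\lesssim h^{-i}$ for $i\le3$.

\begin{lemma}[Cost of one refinement]\label{lem:refine}
Let $k\ge2$ and $(s,S,W)=(s_{k-2},s_{k-1},s_k)$. If $Q$ is a balanced cube
of side $W$ and $\theta$ is smooth and convex, then
\[
 \Big|\int\chi_Q(\mathbf A_s-\mathbf A_S):\nabla^2\theta\Big|
 \lesssim W^{-1/16}\int_Q\mathbf A_W:\nabla^2\theta .
\]
\end{lemma}

\begin{proof}
Write $\chi=\chi_Q$, $D=\mathbf A_s-\mathbf A_S$ and
$\bar\varrho=\varrho_W(x_Q)$.

\emph{Step 1: bounds for the multiplier.}
By convexity, $|\nabla^2\theta|\le\Delta\theta$. After subtracting an affine
function, Poincar\'e's inequality gives
$\|\theta\|_{L^1(Q)}\lesssim W^2\int_Q\Delta\theta$. For a convex function,
the values of $|\theta|$ and $h|\nabla\theta|$ at the centre of a ball of
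radius $h$ are bounded by a constant times the mean of $|\theta|$ over that
ball \cite[\S6.3]{EG}. On the support of $\chi$ we therefore have
\[
 |\theta|\lesssim h\Theta,\qquad|\nabla\theta|\lesssim\Theta,\qquad
 \Theta:=h^{-n-1}W^2\int_Q\Delta\theta .
\]

\emph{Step 2: the two error terms.}
Two integrations by parts give
\begin{equation}\label{eq:parts}
 \int\chi D:\nabla^2\theta
 =-\int\Div D\cdot(\chi\nabla\theta-\theta\nabla\chi)+\int D:\Psi,
 \qquad\Psi:=\theta\nabla^2\chi .
\end{equation}
By Lemma~\ref{lem:tensor}(iii) and \eqref{eq:average}, the first term on the
right is $O(s^{-2}\Theta W^n\bar\varrho)$.

The field $\Psi$ is supported in $Q$, with $|\Psi|\lesssim\Theta/h$ and
$|\nabla\Psi|\lesssim\Theta/h^2$. For $t\le W$ it follows that
\[
 |w_t*\Psi-\Psi|(x)\lesssim t\,\Theta h^{-2}\,W^nw_W(x-x_Q).
\]
On $2Q$ this comes from the Lipschitz bound and the finite first moment of
$w$. Outside $2Q$ it comes from the supremum bound and the estimate
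$w_t(x-y)\lesssim(t/W)^{n+2}w_W(x-x_Q)$ for $y\in Q$. Hence, by
Lemma~\ref{lem:tensor}(i),
\[
 \Big|\int D:\Psi\Big|=\Big|\sum_j\int A_j:(w_s*\Psi-w_S*\Psi)\Big|
 \lesssim Sh^{-2}\Theta W^n\bar\varrho .
\]

\emph{Step 3: comparison with the coarse tensor.}
By \eqref{eq:scales}, $s\ge W^{9/16}$ and $S\le W^{5/6}$. Thus
\eqref{eq:parts} is bounded by a constant times
\[
 (W/h)^{n+1}\big(Ws^{-2}+WSh^{-2}\big)\,\bar\varrho\int_Q\Delta\theta
 \lesssim W^{(n+3)\eps-1/8}\,\bar\varrho\int_Q\Delta\theta .
\]
Since $Q$ is balanced, Lemma~\ref{lem:tensor}(ii) gives
$\mathbf A_W\gtrsim W^{-\eps}\bar\varrho\,I$ on $Q$. Finally,
$(n+4)\eps=1/16$.
\end{proof}

\subsection{The estimate across all scales}

Fix $K\ge2$ and $\tau\in\R^n$. Let $\mathcal D_k$ be the grid of cubes of
side $s_k$ with a vertex at $\tau$. These grids are nested. Take
$Q_0\in\mathcal D_K$, and multiply the densities by constants so that
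\begin{equation}\label{eq:normal}
 \rho_{j,s_K}(x_{Q_0})=1\qquad(1\le j\le n).
\end{equation}
We define families $\TT_K,\dots,\TT_1$, starting from $\TT_K=\{Q_0\}$. A cube
of $\TT_k$ is \emph{active} if it is balanced and $k\ge2$. Otherwise it is
\emph{stopped}. The family $\TT_{k-1}$ consists of the cubes of
$\mathcal D_{k-1}$ contained in $Q^\circ$ for some active $Q\in\TT_k$. By
\eqref{eq:normal}, $Q_0$ is active. Distinct stopped cubes do not overlap.

\begin{theorem}[Critical determinant estimate]\label{thm:critical}
With constants independent of $K$ and $\tau$,
\begin{align}
 \sum_{Q\in\TT_k}\int_Q(\det\mathbf A_{s_k})^p&\lesssim|Q_0|
 \qquad(1\le k\le K),\label{eq:level}\\
 \sum_{k=1}^{K-1}\ \sum_{Q\in\TT_k\ \mathrm{stopped}}\int_Q\Pi_{s_{k-1}}
 &\lesssim|Q_0|.\label{eq:stopped}
\end{align}
\end{theorem}

\begin{proof}
Let $\chi\ge0$ be a cutoff at scale $s_K$, equal to one on $Q_0$ and
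supported in $2Q_0$. Put $P_{K+1}=\chi\mathbf A_{s_K}$ and
$P_K=\chi\mathbf A_{s_{K-1}}$. For $k=K,\dots,2$, define
\[
 P_{k-1}=P_k+\sum_{Q\in\TT_k\ \mathrm{active}}
 \chi_Q(\mathbf A_{s_{k-2}}-\mathbf A_{s_{k-1}}).
\]
By downward induction, $P_k=\mathbf A_{s_{k-1}}$ on every cube of $\TT_k$.
On an active cube of $\TT_k$, the tensor $P_{k-1}$ is then a convex
combination of $\mathbf A_{s_{k-1}}$ and $\mathbf A_{s_{k-2}}$. Hence every
$P_k$ is positive semidefinite. We also have
\begin{equation}\label{eq:identify}
 P_{k+1}=\mathbf A_{s_k}\ \text{ on each }Q\in\TT_k,\qquad
 P_1=\mathbf A_{s_{k-1}}\ \text{ on each stopped }Q\in\TT_k .
\end{equation}

Let $\theta$ be smooth and convex. Sum Lemma~\ref{lem:refine} over the active
cubes of $\TT_k$ and use the first identity in \eqref{eq:identify}. Since
$P_{k+1}:\nabla^2\theta\ge0$ everywhere, we obtain
\[
 \int P_{k-1}:\nabla^2\theta\le\int P_k:\nabla^2\theta
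 +Cs_k^{-1/16}\int P_{k+1}:\nabla^2\theta .
\]
Therefore $N(P_{k-1})\le N(P_k)+Cs_k^{-1/16}N(P_{k+1})$. By \eqref{eq:top},
both $N(P_K)$ and $N(P_{K+1})$ are $O(s_K^{n-1})$. It follows that
\[
 \max_kN(P_k)\lesssim s_K^{n-1}\prod_{k\ge2}\big(1+Cs_k^{-1/16}\big)
 \lesssim s_K^{n-1}.
\]
Lemma~\ref{lem:serre} gives $\int(\det P_k)^p\lesssim|Q_0|$ for every $k$.
Both assertions follow from \eqref{eq:identify} and
Lemma~\ref{lem:tensor}(ii).
\end{proof}

\section{Reduction to confined waves}\label{sec:criterion}

In this section the system has the factorization property.

\subsection{Unbalanced cubes}

\begin{lemma}\label{lem:unbalanced}
Let $k\ge2$, and let $Q$ be a cube of side $W=s_k$ that is not balanced.
With $S=s_{k-1}$ and $c=p\eps/(4n)$,
\[
 \int_Q\Pi\lesssim\int_Q\Pi_S+W^{-c}\,\CC(W)\int_Q(\det\mathbf A_W)^p .
\]
\end{lemma}

\begin{proof}
Put $\sigma=W^{-\eps/(8n)}$, so that $\sigma^{2p}=W^{-c}$. We use the
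notation of Lemma~\ref{lem:tensor}(ii) at the point $x_Q$ and the scale $W$.
Since $Q$ is not balanced, there is $d\in\{1,\dots,n-1\}$ with
$\rho_{(d+1)}\le\sigma^8\rho_{(d)}$. Let $J$ be the set of indices of the
$d$ largest densities.

\emph{Case 1: $\mu_{d+1}\ge\sigma^{-4}\rho_{(d+1)}$.}
Lemma~\ref{lem:tensor}(ii), applied to the other eigenvalues, gives
$\Pi_W(x_Q)\lesssim\sigma^{4p}(\det\mathbf A_W(x_Q))^p$. The claim follows
from \eqref{eq:defC}.

\emph{Case 2: $\mu_{d+1}<\sigma^{-4}\rho_{(d+1)}$.}
Let $V$ be spanned by eigenvectors for $\mu_1,\dots,\mu_d$. For $j\in J$,
\begin{equation}\label{eq:narrow}
 \int\big(w_W*|P_{V^\perp}v_a|^2\big)(x_Q)\,da
 =\tr\big(P_{V^\perp}A_{j,W}(x_Q)\big)
 \le n\mu_{d+1}\le n\sigma^4\rho_{j,W}(x_Q).
\end{equation}
Choose $b\in C_c^\infty(B_2)$ equal to one on $B_1$. Split each wave in
$\rho_j$, $j\in J$, as
\[
 u_a=u_a^\flat+u_a^\sharp,\qquad
 u_a^\flat=b\big(\sigma^{-1}P_{V^\perp}\nu_a(D)\big)u_a .
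\]
This defines $j$-densities $\rho_j^\flat$ and $\rho_j^\sharp$ with
$\rho_j\le2\rho_j^\flat+2\rho_j^\sharp$. The function
$\tilde b(y)=(1-b(y))y/|y|^2$ is bounded with all its derivatives, and
\[
 u_a^\sharp=\sigma^{-1}\,\tilde b\big(\sigma^{-1}P_{V^\perp}\nu_a(D)\big)
 \cdot P_{V^\perp}v_a .
\]
Both multipliers have derivatives of order $|\alpha|$ bounded by
$C\sigma^{-|\alpha|}$. Since $\sigma^{-1}\le S$, Lemma~\ref{lem:mult} and
\eqref{eq:narrow} give
\begin{equation}\label{eq:split}
 \rho^\flat_{j,t}\lesssim\rho_{j,t}\quad(t\ge S),\qquad
 \rho^\sharp_{j,W}(x_Q)\lesssim\sigma^2\rho_{j,W}(x_Q).
\end{equation}

Expand $\Pi$ using the subadditivity of $t\mapsto t^p$. By \eqref{eq:defC}
and \eqref{eq:split}, every term with a factor $\rho_j^\sharp$ has integral
over $Q$ at most
\[
 C\sigma^{2p}\CC(W)|Q|\Pi_W(x_Q)
 \lesssim W^{-c}\CC(W)\int_Q(\det\mathbf A_W)^p.
\]
Call the remaining term $\Pi^\flat$. Let $r$ be the power of two in
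$(\frac1{2\sigma},\frac1\sigma]$. The densities in $\Pi^\flat$ are
$(J,V,r)$-confined. If $s_0$ is large, then $r\ge\max(r_0,L_0)$ and
$S\le r^B$ with $B=B(n)$. Apply \eqref{eq:F} on the subcubes of side $r$,
then Lemma~\ref{lem:step}, then \eqref{eq:split}:
\[
 \int_Q\Pi^\flat\lesssim\int_Q\Pi^\flat_r\lesssim\int_Q\Pi^\flat_S
 \lesssim\int_Q\Pi_S.\qedhere
\]
\end{proof}

\subsection{The endpoint criterion}

\begin{theorem}\label{thm:criterion}
If a system has the factorization property, then all its densities satisfy
\[
 \int_{\R^n}\prod_j\rho_j^{\,p}\lesssim\prod_jM_j^{\,p}.
\]
\end{theorem}

\begin{proof}
Let $K\ge2$, and let $Q_*$ be a cube of side $s_K$. Let $\mathcal B$ be the
set of points that, for some $2\le k\le K$, lie within distance
$3s_k^{1-\eps}$ of the boundary of a cube of $\mathcal D_k$. Choose $\tau$
uniformly in $[0,s_K)^n$. A given point belongs to $\mathcal B$ with
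probability at most $6n\sum_ks_k^{-\eps}$, which is at most $\frac12$ if
$s_0$ is large. We may therefore fix $\tau$ so that
\begin{equation}\label{eq:good}
 \int_{Q_*}\Pi\le2\int_{Q_*\setminus\mathcal B}\Pi .
\end{equation}

Take $Q_0\in\mathcal D_K$ and normalize as in \eqref{eq:normal}. Since
$s_{k-1}\le s_k^{1-\eps}$, a point of an active cube $Q\in\TT_k$ that is not
in $\mathcal B$ lies in a cube of $\TT_{k-1}$. Thus the stopped cubes cover
$Q_0\setminus\mathcal B$. On those in $\TT_1$ we use
$\Pi\lesssim\Pi_{s_0}$, from \eqref{eq:basic}. On the others we use
Lemma~\ref{lem:unbalanced}. Summing with Theorem~\ref{thm:critical}, and
undoing the normalization, we get
\[
 \int_{Q_0\setminus\mathcal B}\Pi
 \lesssim\Big(1+\sum_{k=2}^{K-1}s_k^{-c}\,\CC(s_k)\Big)
 |Q_0|\,\Pi_{s_K}(x_{Q_0}).
\]
At most $2^n$ cubes $Q_0$ overlap $Q_*$, and for each of them
$\Pi_{s_K}(x_{Q_0})\sim\Pi_{s_K}(x_{Q_*})$. By \eqref{eq:good},
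\[
 \CC(s_K)\le C+C\sum_{k=2}^{K-1}s_k^{-c}\,\CC(s_k).
\]
The discrete Gronwall inequality gives
$\CC(s_K)\le C\prod_k(1+Cs_k^{-c})\lesssim1$. By \eqref{eq:basic},
$|Q_*|\Pi_{s_K}(x_{Q_*})\lesssim\prod_jM_j^p$. Centre $Q_*$ at the origin and
let $K\to\infty$.
\end{proof}

\section{Factorization}\label{sec:factor}

\subsection{Slicing along a subspace}

Consider $(J,V,r)$-confined densities, with $d=|J|$ and $r\ge2/\delta$. We may
assume that none of them vanishes identically. Then $V$ contains a vector
within $2\delta$ of $e_j$ for each $j\in J$, so
\begin{equation}\label{eq:close}
 \|P_V-P_{\R^J}\|\le C_n\delta,\qquad
 \R^J:=\operatorname{span}\{e_j:j\in J\}.
\end{equation}
Let $Q$ have side $r$. Choose a Schwartz function $\varphi$ with spectrum in
$B_1$ and $|\varphi|\ge1$ on $[-\frac12,\frac12]^n$. Put
\[
 \tilde u_a=\varphi\Big(\frac{\cdot-x_Q}r\Big)u_a,\qquad
 \tilde\rho_j=\int|\tilde u_a|^2\,da,\qquad
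 G_j(y)=\int_V\tilde\rho_j(z+y)\,dz\quad(y\in V^\perp).
\]
Then $\tilde\rho_j\ge\rho_j$ on $Q$, and
$\|G_j\|_1\lesssim r^n\rho_{j,r}(x_Q)$. We record two facts about spectra.
\begin{enumerate}
\item[(S1)] For $j\in J$, the function $z\mapsto\tilde u_a(z+y)$ on $V$ has
spectrum within $1/r$ of $P_V\Sigma_a(V,r)$.
\item[(S2)] For $j\notin J$, Plancherel's theorem in $z$ gives
$G_j=\iint|g_{a,\zeta}|^2\,d\zeta\,da$, where $\zeta\in V$ and $g_{a,\zeta}$
has spectrum in $\{\eta\in V^\perp:\dist(\zeta+\eta,\Sigma_a)\le1/r\}$.
\end{enumerate}

\begin{lemma}\label{lem:holder}
The bound \eqref{eq:F} follows from the two estimates
\begin{align}
 \Big\|\prod_{j\in J}\tilde\rho_j(\cdot+y)\Big\|_{L^{1/(d-1)}(V)}
 &\lesssim r^{-d}\prod_{j\in J}G_j(y)\quad\text{for a.e. }y,\label{eq:a}\\
 \Big\|\prod_{j\notin J}G_j\Big\|_{L^{1/(n-d-1)}(V^\perp)}
 &\lesssim r^{-(n-d)}\prod_{j\notin J}\|G_j\|_1.\label{eq:b}
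\end{align}
\end{lemma}

\begin{proof}
Use H\"older's inequality in $z$, with $1/p=(d-1)+(n-d)$, and then
\eqref{eq:a}. Next use H\"older's inequality in $y$, with $1/p=d+(n-d-1)$,
and then \eqref{eq:b}. This gives
\[
 \Big\|\prod_{j=1}^n\tilde\rho_j\Big\|_{L^p(\R^n)}
 \lesssim r^{-d}\Big\|\prod_{j=1}^nG_j\Big\|_{L^p(V^\perp)}
 \lesssim r^{-n}\prod_{j=1}^n\|G_j\|_1
 \lesssim r^{n(n-1)}\prod_{j=1}^n\rho_{j,r}(x_Q).
\]
Raise this to the power $p$.
\end{proof}

\subsection{Positively curved hypersurfaces}

An \emph{oval} is a convex body with smooth boundary and positive principal
curvatures. In dimension one it is an interval. A family of ovals is
\emph{uniform} if, modulo translations, it is relatively compact in the space
of ovals with the $C^\infty$ topology. On such a family the inverse Gauss
maps are uniformly Lipschitz, and a ball of fixed radius can be placed inside
each oval tangent to any boundary point.

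Uniformity is preserved by three operations:
\begin{itemize}
\item linear maps from a compact subset of $GL_n(\R)$;
\item orthogonal projections;
\item sections by affine subspaces that contain a point at a fixed positive
depth inside the oval.
\end{itemize}
Indeed, a projection restricts the support function, and a section restricts
the gauge function centred at the interior point. Each operation produces an
oval and depends continuously on its data.

\begin{theorem}[Vector-valued form]\label{thm:thick}
Let $n\ge1$, $\beta>0$, and let $\mathcal K$ be a uniform family of ovals in
$\R^n$. Let $O_1,\dots,O_n$ be sets of unit vectors with
$|\det(\omega_1,\dots,\omega_n)|\ge\beta$ whenever $\omega_j\in O_j$. Let
$r>0$ and $F_j=\int|g_{j,a}|^2\,da$. Suppose that each $g_{j,a}\in L^2(\R^n)$
has spectrum within $1/r$ of the set of boundary points of some
$K_{j,a}\in\mathcal K$ whose outer unit normal lies in $O_j$. Then
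\[
 \Big\|\prod_jF_j\Big\|_{L^{1/(n-1)}(\R^n)}
 \le C(n,\beta,\mathcal K)\,r^{-n}\prod_j\|F_j\|_1 .
\]
\end{theorem}

\begin{proof}
For $n=1$ this is Bernstein's inequality. Let $n\ge2$, and assume the theorem
in all lower dimensions.

\emph{Step 1: the factorization property.}
Consider a system whose caps lie on the boundaries of ovals in a uniform
family, with $\nu$ pointing outward. We verify \eqref{eq:a} and \eqref{eq:b}
for large $r$.

Let $j\in J$ and $\xi\in\Sigma_a(V,r)\subset\partial K$. The unit normal at
$\xi$ is within $O(1/r)$ of a unit vector $\omega\in V$ with
$|\omega-e_j|\le C_n\delta$. The point $\xi^*\in\partial K$ with outer normal
$\omega$ satisfies $|\xi-\xi^*|\lesssim1/r$. Moreover, $P_V\xi^*$ is the
boundary point of the oval $P_VK$ with outer normal $\omega$. The sets of
unit vectors of $V$ within $C_n\delta$ of $e_j$, $j\in J$, satisfy the
determinant condition in $V$ with $\beta=\frac12$. By (S1), the theorem in
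dimension $d$, with $r/C$ in place of $r$, gives \eqref{eq:a}.

Let $j\notin J$, and let $\xi=\zeta+\eta$ be within $1/r$ of
$\Sigma_a\subset\partial K$. By \eqref{eq:close}, $V^\perp$ contains a unit
vector $e$ with $|e-e_j|\le C_n\delta$. Moving from $\xi$ along the line
$\xi+\R e$ by $O(1/r)$, we reach a point $\xi^*\in\partial K$ whose outer
normal $\omega$ satisfies $|\omega-e_j|\le C_n\delta$. For a small fixed
$t>0$, the point $\xi^*-te$ lies in $\zeta+V^\perp$ at a fixed depth inside
$K$. Hence the relevant sections $K\cap(\zeta+V^\perp)$ form a uniform
family. The outer normal of the section at $\xi^*$ is
$P_{V^\perp}\omega/|P_{V^\perp}\omega|$, which is within $C_n\delta$ of
$e_j$. By (S2), the theorem in dimension $n-d$ gives \eqref{eq:b}.

The constants are uniform in $V$. By Lemma~\ref{lem:holder}, the system has
the factorization property, so Theorem~\ref{thm:criterion} applies to it.

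\emph{Step 2: from caps to their neighbourhoods.}
If $r$ is bounded above by a constant, every spectrum lies in a ball of
radius $O(1/r)$. Bernstein's and Minkowski's inequalities give
$\|F_j\|_{n/(n-1)}\lesssim r^{-1}\|F_j\|_1$, and H\"older's inequality
concludes. So let $r$ be large.

Divide each $O_j$ into boundedly many pieces of small diameter, and split the
spectra accordingly. It suffices to treat one piece for each $j$. Pick
$\omega_j$ in the $j$th piece and substitute $x\mapsto Tx$, where $T$ has
columns $\omega_j$. The matrices $T$ lie in a compact set determined by
$\beta$, so the transformed ovals form a uniform family. The normals
$\omega_j$ become $e_j$.

Near its point with outer normal $e_j$, each transformed boundary is a graph
$\xi_j=\phi(\xi')$ with a critical point there. Cutting off $\phi$ minus its
critical value at a small fixed radius produces a $j$-cap, and these caps
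form a system as in Step~1. If the pieces were chosen small enough and $r$ is
large, the spectrum of $g=g_{j,a}$ lies in
\[
 \{\xi'\in\Omega,\ |\xi_j-\phi(\xi')|\le C/r\}.
\]
Fourier inversion then gives
\[
 g(x)=\int_{|t|\le C/r}e^{itx_j}E_\Sigma f_t(x)\,dt,\qquad
 \int\|f_t\|_2^2\,dt\sim\|g\|_2^2 .
\]
By Cauchy--Schwarz, $|g|^2\le(2C/r)\int|E_\Sigma f_t|^2\,dt$. Thus $F_j$ is
dominated by a $j$-density with $M_j\lesssim r^{-1}\|F_j\|_1$.
Theorem~\ref{thm:criterion} completes the induction.
\end{proof}

\subsection{Analytic surfaces in three dimensions}

We use the o-minimal structure $\R_{\mathrm{an}}$, in which analytic
functions restricted to compact balls are definable. We need three standard
facts.
\begin{enumerate}
\item[(O1)] A definable family of subsets of $\R^3$ can be partitioned into
finitely many definable families with the following property. Any two points
$\xi,\tilde\xi$ of a member are joined inside it by a piecewise $C^1$ arc of
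length at most $C|\xi-\tilde\xi|$ \cite{KP}.
\item[(O2)] One can choose a point definably from each nonempty member of a
definable family \cite{vdD}.
\item[(O3)] In a definable family of maps from subsets of $\R$ to $\R^3$,
each domain splits into boundedly many points and intervals on which the map
is $C^1$ with monotone coordinates \cite{vdD}.
\end{enumerate}

\begin{lemma}\label{lem:analytic}
Let $n=3$. A finite system in which each $\phi$ is real-analytic near
$\Omega$ has the factorization property.
\end{lemma}

\begin{proof}
Call a set \emph{$j$-thin} if any two of its points satisfy
\[
 |\xi_j-\tilde\xi_j|\le C_0\delta|\xi-\tilde\xi|+C/r,
\]
where $C_0$ is absolute and $C$ depends on the system. An
$O(1/r)$-neighbourhood of a $j$-thin set is $j$-thin.

\emph{Step 1: thin spectra suffice.}
Let $U$ be $V$ or $V^\perp$, with index set $J$ or its complement,
respectively. Suppose that $g_j\in L^2(U)$ has spectrum in a $j$-thin set
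$N_j\subset U$, for each $j$ in the index set. We use \eqref{eq:close}. If
$\dim U=1$, then $N_j$ has diameter $O(1/r)$, so
$\|g_j\|_\infty^2\lesssim r^{-1}\|g_j\|_2^2$. If $\dim U=2$, with indices
$i$ and $j$, then every set $N_i\cap(\eta-N_j)$ has diameter $O(1/r)$.
Plancherel's theorem and Cauchy--Schwarz give
\[
 \|g_ig_j\|_2^2\lesssim r^{-2}\|g_i\|_2^2\|g_j\|_2^2 .
\]
Both bounds extend to bounded unions of thin sets, and both can be integrated
in the parameters.

The spectra in (S2) are $j$-thin, because $|\nabla\phi|\le\delta$. This
proves \eqref{eq:b}. For \eqref{eq:a}, it remains by (S1) to cover
$P_V\Sigma(V,r)$ by boundedly many $j$-thin sets when $j\in J$.

\emph{Step 2: the projected sets.}
Choose an orthonormal basis of $V$ within $C_n\delta$ of $(e_i)_{i\in J}$.
Let $\zeta_1$ be the coordinate corresponding to $e_j$. If $d=2$, let
$\zeta_2$ be the other coordinate. Along an arc in $\Sigma(V,r)$ we have
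$\nu\cdot\dot\xi=0$, and hence
\begin{equation}\label{eq:arc}
 |\dot\zeta_1|\le C_n\delta|\dot\zeta_2|+Cr^{-1}|\dot\xi|.
\end{equation}
The $\zeta_2$ term is absent if $d=1$. The sets $\Sigma(V,r)$ form a bounded
definable family, parametrized by the basis and by $r$. If $d=1$, then (O1)
and \eqref{eq:arc} cover $P_V\Sigma(V,r)$ by boundedly many sets of diameter
$O(1/r)$, as required.

If $d=2$, apply (O1) to the slices $\Sigma(V,r)\cap\{\zeta_2=t\}$, with $t$
as an additional parameter. This gives boundedly many pieces $B_l(t)$. By
\eqref{eq:arc}, each $P_VB_l(t)$ has diameter $O(1/r)$. Use (O2) to choose
$\gamma_l(t)\in B_l(t)$ whenever this set is nonempty, and split the domain
of $\gamma_l$ by (O3). On each resulting interval $I$, the curve $\gamma_l$
has bounded length and $\zeta_2(\gamma_l(t))=t$. Integrating \eqref{eq:arc}
gives
\[
 |\zeta_1(\gamma_l(t))-\zeta_1(\gamma_l(t'))|\le C_n\delta|t-t'|+C/r
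 \qquad(t,t'\in I).
\]
So $\bigcup_{t\in I}P_VB_l(t)$ is $j$-thin. Each of the boundedly many
remaining values of $t$ contributes a set of diameter $O(1/r)$. This proves
\eqref{eq:a}, and Lemma~\ref{lem:holder} applies.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:elliptic} and~\ref{thm:analytic}]
Given points $\xi^{(j)}\in S_j$, transversality provides a linear change of
variables after which the normal at $\xi^{(j)}$ is $e_j$. A sufficiently
small neighbourhood of $\xi^{(j)}$ in the hypersurface then lies in a
$j$-cap, on which surface measure is comparable to $d\xi'$. By compactness,
we can divide each $S_j$ into finitely many pieces so that every $n$-tuple of
pieces has this form after a linear change of variables. It suffices to prove
\eqref{eq:main} for one such tuple.

In Theorem~\ref{thm:elliptic}, a small piece of a hypersurface with definite
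second fundamental form lies on the boundary of an oval, and we orient the
normals outward. Step~1 of the proof of Theorem~\ref{thm:thick} shows that
the resulting system has the factorization property. In
Theorem~\ref{thm:analytic}, the same property follows from
Lemma~\ref{lem:analytic}. In both cases, Theorem~\ref{thm:criterion} with
$\rho_j=|E_jf_j|^2$ gives
\[
 \int_{\R^n}\prod_j|E_jf_j|^{2/(n-1)}
 \lesssim\prod_j\|f_j\|_2^{2/(n-1)},
\]
which is \eqref{eq:main}.
\end{proof}

\end{document}
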